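\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\codim}{\operatorname{codim}}

\title{Optimal almost-periodicity via entropy,\\ with applications to the Bogolyubov--Ruzsa lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A\subseteq\F_2^n$ have density $\alpha$, and put $L=\log(2/\alpha)$. We prove that for every $k\ge2$ the $k$-fold convolution of $A$ is almost-periodic in $L^1$ over a subspace of codimension $O(L^{k/(k-1)})$. This matches a lower bound of Hosseini, Kelley and Lovett. The proof shows that, up to an absolute constant, the rate at which a convolution operator on $\F_2^n$ contracts relative entropy can be tested on subspaces.

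It follows that $2kA$ contains a subspace of codimension $d=O(L^{k/(k-1)})$, and we give an algorithm that finds one in time $2^{O(d)}n^2\log n$. The algorithm of Ben-Sasson, Ron-Zewi, Tulsiani and Wolf achieves codimension $O(L^4)$ in $4A$. The best previous existence bounds were $O(L^3)$ for $4A$ and $O(L^2)$ for $8A$. We obtain $O(L^2)$ and $O(L^{4/3})$, and $O(L^{1+\eps})$ with $O(1/\eps)$ summands.

We also prove that $A+A$ contains a subspace of dimension $\lfloor cn/L^3\rfloor$ for an absolute constant $c>0$. This improves exponentially on the dependence on $\alpha$ in Sanders's bound $\Omega(\alpha n)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Convolution makes a dense subset of $\F_2^n$ nearly invariant under many translations. Croot and Sisask \cite{CS} made this precise by a sampling argument, and Sanders \cite{San12} showed that the translations can be taken to fill a large subspace. Many bounds in additive combinatorics now depend on the codimension of that subspace. Throughout this introduction $A\subseteq\F_2^n$ has density $\alpha$, we write $L=\log(2/\alpha)$, and $\mu_A$ is the uniform probability density on $A$.

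Sanders's argument gives codimension $O(L^4)$. Fei \cite{Fei} and, independently, Hosseini, Kelley and Lovett \cite{HKL} recently reduced this to $O(L^3)$, with invariance of $\mu_A*\mu_A$ measured in $L^1$. The latter authors also obtained $O(L^2)$ for the fourfold convolution, and showed that the $k$-fold convolution $\mu_A^{*k}$ can require codimension $\Omega(L^{k/(k-1)})$.

We prove that this lower bound is the truth for every $k\geq2$ (Theorem~\ref{thm:ap}). The result comes from an inequality for the entropy of sums (Theorem~\ref{thm:contraction}). Suppose that every $d$-dimensional linear image of a random vector $Y$ is within $\lambda d$ bits of full entropy, for every $d$. Then adding $Y$ to any independent $X$ multiplies the number of bits missing from $X$ by $O(\lambda)$.

\medskip\noindent\textbf{Applications.}
The Bogolyubov--Ruzsa lemma finds a subspace inside an iterated sumset $mA=A+\dots+A$. The polynomial Bogolyubov conjecture asks for codimension $O(L)$ with $m$ an absolute constant. For $4A$, the results above give $O(L^4)$ \cite{San12} and $O(L^3)$ \cite{Fei,HKL}. With more summands the record is $O(L^2)$, proved for $12A$ by Polcyn, Reiher and Schoen \cite{PRS} and for $8A$ in \cite{HKL}. In Section~\ref{sec:br} we show that
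\[
2kA\ \text{ contains a subspace of codimension }\ O\big(L^{k/(k-1)}\big),
\]
with a constant independent of $k$. The exponent is $2$ for $4A$, $3/2$ for $6A$ and $4/3$ for $8A$, and it tends to $1$. Codimension $O(L)$ is reached with $O(\log(2L))$ summands. The conjecture itself remains open.

Ben-Sasson, Ron-Zewi, Tulsiani and Wolf \cite{BRTW} turned Sanders's theorem into an algorithm. Given a membership oracle for $A$, it finds a subspace of codimension $O(L^4)$ in $4A$ in time $2^{O(L^4)}n^3\log n$. In Section~\ref{sec:algo} we make our bound algorithmic for every $k$. For $4A$ this gives codimension $O(L^2)$ in time $2^{O(L^2)}n^2\log n$. The application in \cite{BRTW} was a quadratic Goldreich--Levin theorem. We do not revisit it, since a polynomial-time version is now known \cite{ADGG}.

A further problem treated in \cite{BRTW} is to find subspaces in $A+A$. Green \cite{Green} obtained dimension $\Omega(\alpha^2n)$ and Sanders \cite{San11} obtained $\Omega(\alpha n)$. The sampling method gives $\Omega(\alpha n/L^3)$ \cite{CLS,BRTW}. In Section~\ref{sec:sumsets} we remove the factor $\alpha$ from this last bound. We also show that $3A$ contains an affine subspace of codimension $O(L^4)$.

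\medskip\noindent\textbf{Entropy vs.\ sampling.}
The sampling proofs draw at least of order $L$ points from $A$, and each point costs about $L$ in codimension. To go below $L^2$ we use instead the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}. As a result our constants are very large, and we treat only $\F_2^n$, whereas the cubic bounds of \cite{Fei,HKL} hold in all finite abelian groups.

Several ideas are borrowed. Section~\ref{sec:power} uses the fibring identity and the endgame of \cite{GGMT}, iterated along Ar{\i}kan's polarization tree \cite{Ari}. Cohen and Zakharov \cite{CZ} applied the tools of \cite{GGMT} to sets of moderate doubling, and merged the subspaces attached to different fibres by sampling. Park \cite{Park} sharpened their result quantitatively. Those papers concern subspaces of small dimension, and Lemma~\ref{lem:growth} adapts their strategy to small codimension. In Section~\ref{sec:linear}, splitting along critical subspaces and comparing a variable with two copies of itself are techniques from the study of Brascamp--Lieb and related information inequalities \cite{BCCT,GN}. Section~\ref{sec:sumsets} uses the sifting and positivity arguments of Kelley and Meka \cite{KM}.

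\section{Preliminaries}

Logarithms are to base $2$. The letter $G$ denotes a vector space over $\F_2$ of finite dimension $n$. Norms, inner products and convolutions on $G$ use the uniform probability measure. We write $\mu_A=(|G|/|A|)1_A$ and $\tau_vf(x)=f(x+v)$. The Fourier transform on $\F_2^n$ is $\widehat f(\gamma)=\E_xf(x)(-1)^{\gamma\cdot x}$.

All random variables take finitely many values. Entropy and mutual information are denoted by $H$ and $I$. The entropic Ruzsa distance is $d[X;Y]=H(X'+Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. We quote two results.

\begin{theorem}[Entropic Freiman--Ruzsa theorem {\cite[Theorem 1.8]{GGMT}}]\label{thm:pfr}
For every $G$-valued $Z$ there is a subspace $U\le G$ such that $2d[Z;\mathrm{Unif}(U)]\le 11\,d[Z;Z]$.
\end{theorem}

\begin{lemma}[Entropic Balog--Szemer\'edi--Gowers lemma {\cite[Lemma A.2]{GGMT}}]\label{lem:bsg}
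Let $T_1,T_2$ be jointly distributed in $G$, and let $T=T_1+T_2$. Then
\[
\E_{t\sim T}\,d\big[(T_1\mid T=t);(T_2\mid T=t)\big]\le 3I(T_1;T_2)+2H(T)-H(T_1)-H(T_2).
\]
\end{lemma}

A \emph{source} on $G$ is a pair $\X=(X,\omega)$, where $X$ is $G$-valued and $\omega$, the \emph{side information}, is jointly distributed with $X$. Its \emph{deficiency} is
\[
D(\X)=n-H(X\mid\omega),
\]
and its \emph{slope} is $D(\X)/n$. A random variable or a distribution is regarded as a source with no side information. The sum of $\X=(X,\omega)$ and $\Y=(Y,\omega')$ is $\X+\Y=(X+Y,(\omega,\omega'))$. It is always formed from independent copies, even in $\X+\X$. We have $D(\X+\Y)\le\min(D(\X),D(\Y))$.

For subspaces $U\le V\le G$, choose a linear projection $p$ of $G$ onto $V$. The \emph{layer} $\X_{V/U}$ is the following source on $V/U$:
\[
\X_{V/U}=\big(p(X)\bmod U,\ (\omega,\ X\bmod V)\big).
\]
We abbreviate $\X_{V/\{0\}}$ to $\X_V$. A different $p$ translates the variable by a function of the side information, which affects none of our quantities. The chain rule gives
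\begin{equation}\label{eq:chain}
D(\X_{G/U})=D(\X_{G/V})+D(\X_{V/U}).
\end{equation}
In particular, no layer has larger deficiency than $\X$.

We call $\X$ \emph{$\lambda$-spread} if $D(\X_{G/V})\le\lambda\codim V$ for every $V\le G$. We call it \emph{balanced} if this holds with $\lambda$ equal to its slope. Discarding side information cannot increase deficiency, so it preserves the property of being $\lambda$-spread.

Given a flag $G=V_0>V_1>\dots>V_r=\{0\}$, write $\X_i=\X_{V_{i-1}/V_i}$. The source $(\X+\Y)_i$ is obtained from $\X_i+\Y_i$ by discarding side information. Hence
\begin{equation}\label{eq:flag}
\sum_{i\le j}D(\X_i)=D(\X_{G/V_j}),\qquad D(\X+\Y)\le\sum_{i\le r}D(\X_i+\Y_i).
\end{equation}

\begin{lemma}[Regularization]\label{lem:reg}
Let $\X$ be a source on $G$.
\begin{enumerate}
\item For every $\lambda>0$ there is a subspace $V$ with $\codim V\le D(\X)/\lambda$ such that $\X_V$ is $\lambda$-spread.
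\item There is a flag along which the layers of $\X$ are balanced and have non-increasing slopes. We call it a \emph{balancing flag} for $\X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, let $V$ maximize $D(\X_{G/V})-\lambda\codim V$. Comparison with $G$ bounds the codimension. Comparison with each $U\le V$, using \eqref{eq:chain}, shows that $\X_V$ is $\lambda$-spread.

For the second part, let $V_i$ be a proper subspace of $V_{i-1}$ that maximizes the slope of $\X_{V_{i-1}/V_i}$. Each layer is then balanced. If layer $i+1$ had a larger slope than layer $i$, then $V_{i+1}$ would have been a better choice than $V_i$.
\end{proof}

We shall use summation by parts in the following form. If $x_1\ge\dots\ge x_r\ge0$ and $\sum_{i\le j}a_i\le\sum_{i\le j}b_i$ for all $j$, then $\sum_i x_ia_i\le\sum_i x_ib_i$.

\section{Entropy-based proofs of almost-periodicity results}

The strongest earlier statement of the kind we consider is the following.

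\begin{proposition}[{\cite[Theorems 2--4]{HKL}}]\label{prop:hkl}
Let $A\subseteq\F_2^n$ have density $\alpha$, let $L=\log(2/\alpha)$, and let $0<\eps\le1/4$. The inequality $\|\tau_v\mu_A^{*k}-\mu_A^{*k}\|_1\le\eps$ holds for all $v$ in a subspace of codimension $O(\eps^{-4}L^3)$ when $k=2$, and of codimension $O(\eps^{-2}L^2)$ when $k=4$. For every $k\ge2$ there are sets of arbitrarily small density for which codimension $\Omega_{k,\eps}(L^{k/(k-1)})$ is necessary.
\end{proposition}

We close the gap between these bounds.

\begin{theorem}[Optimal almost-periodicity]\label{thm:ap}
Let $A\subseteq\F_2^n$ have density at least $\alpha$, and let $L=\log(2/\alpha)$. For all $k\ge2$ and $0<\eps\le1$ there is a subspace $V$ with
\[
\codim V=O\big(\eps^{-2/(k-1)}L^{k/(k-1)}\big)
\]
such that $\|\tau_v\mu_A^{*k}-\mu_A^{*k}\|_1\le\eps$ for all $v\in V$. The implied constant is absolute.
\end{theorem}

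Almost all of the work goes into the next inequality.

\begin{theorem}[Contraction of deficiency]\label{thm:contraction}
There is an absolute constant $C$ such that, for every source $\X$ and every $\lambda$-spread source $\Y$ on $G$,
\[
D(\X+\Y)\le C\lambda\,D(\X).
\]
\end{theorem}

If $\X$ is uniform on a subspace $V$, then $D(\X)=\codim V$ and $D(\X+\Y)=D(\Y_{G/V})$. So the hypothesis is exactly the conclusion for subspaces, with $1$ in place of $C$. From now on $C$ denotes the constant in this theorem.

Section~\ref{sec:power} treats the case $\X=\Y$, with a small power of $\lambda$ in place of $\lambda$. Section~\ref{sec:linear} deduces the full theorem from that case, and Section~\ref{sec:subspace} derives Theorem~\ref{thm:ap}.

\subsection{A power saving for two equal summands}\label{sec:power}

Put $c_0=1/264$ and $\rho=\log_8(1+c_0)$, and write $s(\X)=D(\X+\X)$.

\begin{proposition}[Power saving]\label{prop:power}
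If $\X$ is $\lambda$-spread, then $s(\X)\le19\lambda^{\rho}D(\X)$. Consequently $\X+\X$ is $\psi(\lambda)$-spread, where $\psi(\lambda)=19\lambda^{1+\rho}$.
\end{proposition}

From independent copies $(X_1,\omega_1)$ and $(X_2,\omega_2)$ of $\X$ we form two new sources,
\[
\X^-=\X+\X,\qquad \X^+=\big(X_1,\ (X_1+X_2,\omega_1,\omega_2)\big).
\]
By the chain rule,
\begin{equation}\label{eq:conserve}
D(\X^+)+D(\X^-)=2D(\X).
\end{equation}
Thus replacing $\X$ by a random one of $\X^\pm$ preserves $D$ on average. We show that it increases $s$ by a constant factor on average, up to a small error, as long as the sources stay spread. Since $s\le D$ always holds, $s$ must have been small at the start.

\begin{lemma}\label{lem:growth}
If $\X^+$ is $\lambda$-spread, where $0<\lambda\le1$, then
\[
\tfrac12\big(s(\X^+)+s(\X^-)\big)\ge(1+c_0)s(\X)-8c_0\lambda D(\X).
\]
\end{lemma}

\begin{proof}
Take four independent copies $(X_i,\omega_i)$ of $\X$, and put
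\[
\omega=(\omega_1,\dots,\omega_4),\quad S=X_1+X_2+X_3+X_4,\quad T_1=X_1+X_2,\quad T_2=X_1+X_3.
\]
From the definitions,
\[
2s(\X)=2n-H(T_1,S\mid\omega),\quad s(\X^-)=n-H(S\mid\omega),\quad s(\X^+)=n-H(T_1\mid T_2,S,\omega).
\]
Therefore
\begin{equation}\label{eq:fibring}
s(\X^+)+s(\X^-)-2s(\X)=I(T_1;T_2\mid S,\omega)=:\iota.
\end{equation}
We shall prove that
\begin{equation}\label{eq:goal}
s(\X^+)\le132\iota+8\lambda D(\X).
\end{equation}
This suffices: $s(\X^+)\ge s(\X)$, so \eqref{eq:goal} gives $\iota/2\ge c_0(s(\X)-8\lambda D(\X))$.

\smallskip\noindent\emph{A subspace for each pair of fibres.}
By symmetry, $T_1$, $T_2$ and $T_1+T_2=X_2+X_3$ have the same entropy given $(S,\omega)$. Apply Lemma~\ref{lem:bsg} for each value of $(S,\omega)$ and average. The right-hand side becomes $3\iota$.

Conditioning on $(T_1+T_2,S,\omega)$ is the same as conditioning on
\[
a=(X_1+X_4,\omega_1,\omega_4)\quad\text{and}\quad b=(X_2+X_3,\omega_2,\omega_3).
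\]
These are independent copies of the side information of $\X^+$. Let $P_a$ be the law of $X_1$ given $a$. Given $(a,b)$, the variable $T_1$ has law $Z_{ab}=P_a+P_b$, and $T_2$ is a translate of $T_1$. So $\E\,d[Z_{ab};Z_{ab}]\le3\iota$.

Let $U_{ab}$ be the subspace given by Theorem~\ref{thm:pfr} for $Z_{ab}$, and set
\[
e_{ab}=2d[Z_{ab};\mathrm{Unif}(U_{ab})]=2H(Z_{ab}\bmod U_{ab})+\dim U_{ab}-H(Z_{ab}).
\]
Then $e:=\E e_{ab}\le33\iota$. The formula shows that $e_{ab}\ge D(Z_{ab})-\codim U_{ab}$. It also shows that $e_{ab}\ge H(Z_{ab}\bmod U_{ab})$, because $H(Z_{ab})\le H(Z_{ab}\bmod U_{ab})+\dim U_{ab}$. Hence
\begin{equation}\label{eq:local}
\E\codim U_{ab}\ge s(\X^+)-e,\qquad H(P_a\bmod U_{ab})\le e_{ab},\qquad H(P_b\bmod U_{ab})\le e_{ab}.
\end{equation}

\smallskip\noindent\emph{Merging the subspaces.}
Let $a,b_1,b_2,\dots$ be independent copies of the side information of $\X^+$. Put $K_0=G$, $K_j=\bigcap_{i\le j}U_{ab_i}$ and $d_j=\E\codim K_j$. By \eqref{eq:local} and subadditivity of entropy,
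\[
\codim K_j=D\big((P_a)_{G/K_j}\big)+H(P_a\bmod K_j)\le D(P_a)+\sum_{i\le j}e_{ab_i}.
\]
So $d_j\le D(\X^+)+je$. Now write $b=b_{j+1}$. In the same way,
\[
\codim(K_j+U_{ab})\le D\big((P_b)_{G/K_j}\big)+e_{ab}.
\]
The right-hand side has expectation at most $\lambda d_j+e$, because $b$ is independent of $K_j$ and $\X^+$ is $\lambda$-spread. Since $\codim K_{j+1}=\codim K_j+\codim U_{ab}-\codim(K_j+U_{ab})$, we get
\[
d_{j+1}-d_j\ge s(\X^+)-2e-\lambda d_j.
\]
Sum this over $0\le j<r$, where $r=\lfloor1/\lambda\rfloor\ge1/(2\lambda)$. The result is
\[
r\big(s(\X^+)-2e\big)\le2\big(D(\X^+)+re\big).
\]
Thus $s(\X^+)\le4e+4\lambda D(\X^+)$, and \eqref{eq:goal} follows from $e\le33\iota$ and \eqref{eq:conserve}.
\end{proof}

To iterate the lemma we need all the iterates to be spread, and one source controls them all. For a word $\sigma$ in the symbols $+$ and $-$, let $\X^\sigma$ be the corresponding iterate. From $m$ independent copies of $\X$ define
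\[
\X^{[m]}=\big(X_1,\ (X_1+X_2,\dots,X_1+X_m,\omega_1,\dots,\omega_m)\big).
\]

\begin{lemma}\label{lem:tree}
We have $D(\X^{[m]})\le mD(\X)$, and $(\X^{[m]})_V=(\X_V)^{[m]}$ for every subspace $V$. If $\X^{[2^j]}$ is $\lambda$-spread, then so is $\X^\sigma$ for every word $\sigma$ of length at most $j$.
\end{lemma}

\begin{proof}
The $m-1$ sums $X_1+X_i$ have joint entropy at most $(m-1)n$, so the chain rule gives the first claim. In the second claim, both sources have the variable $p(X_1)$. In both, the side information is equivalent to the collection of all $\omega_i$, all $X_i\bmod V$ and all $p(X_1+X_i)$.

For the last claim, induction on the length of $\sigma$ shows that $\X^\sigma$ has the following shape. Its variable is an $\F_2$-linear form $\ell(X_1,\dots,X_m)$ in $m\le2^j$ copies. Its side information consists of the $\omega_i$ and some linear forms $\ell_1,\dots,\ell_t$ in the $X_i$, whose span does not contain $\ell$.

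Choose $z\in\F_2^m$ with $\ell(z)=1$ and $\ell_1(z)=\dots=\ell_t(z)=0$. Let $J$ be its support, and fix $i_0\in J$. Reveal $X_i$ for $i\notin J$, and $X_{i_0}+X_i$ for $i\in J$. These data determine the values of $\ell_1,\dots,\ell_t$ and of $\ell(X_1,\dots,X_m)+X_{i_0}$. So we have obtained $\X^{[|J|]}$, up to a known translation and independent side information. That source has less side information than $\X^{[2^j]}$, so it is $\lambda$-spread. Hence so is $\X^\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:power}]
We may assume that $0<\lambda\le1$. Put $\Delta=D(\X)$, $j=\lfloor\log_8(1/\lambda)\rfloor$ and $\nu=2^{-j}$. Apply Lemma~\ref{lem:reg} to $\X^{[2^j]}$ with parameter $\nu$. By Lemma~\ref{lem:tree}, we obtain a subspace $V$ of codimension at most $4^j\Delta$ such that, with $\Y=\X_V$, every $\Y^\sigma$ with $|\sigma|\le j$ is $\nu$-spread.

Let $s_i$ be the average of $s(\Y^\sigma)$ over the words of length $i$. By \eqref{eq:conserve}, the corresponding average of $D(\Y^\sigma)$ is $D(\Y)\le\Delta$. Lemma~\ref{lem:growth} therefore gives
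\[
s_{i+1}-8\nu\Delta\ge(1+c_0)(s_i-8\nu\Delta)\qquad(0\le i<j).
\]
As $s_j\le\Delta$, we find that $s(\Y)=s_0\le 8\nu\Delta+(1+c_0)^{-j}\Delta\le9(1+c_0)^{-j}\Delta$. By \eqref{eq:flag},
\[
s(\X)\le D(\X_{G/V})+s(\Y)\le\big(4^j\lambda+9(1+c_0)^{-j}\big)\Delta\le\big(\lambda^{1/3}+18\lambda^\rho\big)\Delta\le19\lambda^\rho\Delta.
\]
For the second assertion, apply the first to each quotient $\X_{G/U}$. This quotient is $\lambda$-spread and has deficiency at most $\lambda\codim U$.
\end{proof}

\subsection{From a power saving to linear contraction}\label{sec:linear}

Here is the plan for Theorem~\ref{thm:contraction}. Splitting along flags reduces us to balanced sources, and the theorem is trivial when the slope $y$ of $\Y$ is bounded below. When $y$ is small, we pass from $\Y$ to $\Y^+$. This at most doubles the slope, and it at least doubles $D(\X+\Y)$ up to an error term. Proposition~\ref{prop:power} makes the relative error about $y^\rho$, which is summable over dyadic values of $y$. We absorb these errors by proving the theorem with a slightly concave function of $y$.

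The doubling step is the following inequality. It extends the case of Lemma~\ref{lem:bsg} with $T_1,T_2$ independent by allowing an extra summand.

\begin{lemma}[Doubling inequality]\label{lem:double}
Let $\X,\Y$ be sources on $G$. Let $b$ be the side information of $\Y^+$, and let $P_b$ be the law of its variable given $b$. Then
\[
2D(\X+\Y)\le\E_b\big[D(\X+P_b)+D(\X+P_b+P_b)\big].
\]
\end{lemma}

\begin{proof}
Take one copy of $\X$ and two of $\Y$, all independent, and condition on their side information. This leaves independent variables $X,Y_1,Y_2$. Put $B=Y_1+Y_2$. Let $(Y_1',Y_2')$ be a conditionally independent copy of $(Y_1,Y_2)$ given $B$, with $X$ independent of all of these. It is enough to prove
\begin{equation}\label{eq:double}
H(X+Y_1)+H(X+Y_2)\ge H(X+Y_1\mid B)+H(X+Y_1+Y_1'\mid B),
\end{equation}
and then to average over the side information.

Let $R=X+Y_2+Y_1'$. Since $Y_1'+Y_2'=B$, we have $R+Y_2'=X+Y_1$. Hence
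\[
H(X+Y_1)\ge H(R\mid Y_2')=H(R)-I(R;Y_2').
\]
For the first term, $H(R)\ge H(R\mid B)=H(X+Y_1+Y_1'\mid B)$. For the second, note that $Y_1'$ and $Y_2'$ are independent, so
\begin{align*}
I(R;Y_2')&\le I(X+Y_2,Y_1';Y_2')=I(X+Y_2;Y_2'\mid Y_1')\le I(X+Y_2;Y_1',Y_2')\\
&=I(X+Y_2;B)=H(X+Y_2)-H(X+Y_1\mid B).
\end{align*}
Together these bounds give \eqref{eq:double}.
\end{proof}

The concave function comes from the next lemma, an exercise in calculus that is carried out in Appendix~\ref{app:phi}.

\begin{lemma}\label{lem:phi}
There are absolute constants $y_0,c_1,C>0$ and concave non-decreasing functions $\varphi,\theta:[0,\infty)\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item $\varphi(y)\le Cy$ for all $y$, and $\varphi(y_0)=1$.
\item $\varphi(y)+\varphi(\psi(y))\le\theta(y)$ for all $y$.
\item $\frac12\theta(2y)\le\varphi(y)-c_1y^{1+\rho}$ for $y\le y_0$.
\end{enumerate}
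\end{lemma}

Call $\kappa\ge0$ \emph{admissible} if, in every dimension $n\geq1$, all balanced sources $\X,\Y$ of slopes $x,y$ satisfy
\begin{equation}\label{eq:adm}
D(\X+\Y)\le n\big(x\varphi(y)+\kappa\big).
\end{equation}
Such a bound extends to sources that are not balanced.

\begin{lemma}[Splitting]\label{lem:split}
Let $\kappa$ be admissible, and let $\X,\Y$ be sources on $G$.
\begin{enumerate}
\item If $\Y$ is $\nu$-spread, then $D(\X+\Y)\le\varphi(\nu)D(\X)+\kappa n$.
\item Let $\X$ be $\lambda$-spread. Suppose that along some flag the layers $\Y_i$ have dimensions $n_i$ and are $\nu_i$-spread, where $\nu_1\ge\nu_2\ge\cdots$. Then $D(\X+\Y)\le\lambda\sum_in_i\varphi(\nu_i)+\kappa n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 in dimensions up to $n$ implies part 2 in dimensions up to $n$. Indeed, together with \eqref{eq:flag} it gives $D(\X+\Y)\le\sum_i\varphi(\nu_i)D(\X_i)+\kappa n$. We have $\sum_{i\le j}D(\X_i)\le\lambda\sum_{i\le j}n_i$ for every $j$, so summation by parts gives the claim.

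We prove part 1 by induction on $n$. If both sources are balanced, as they are when $n=1$, it follows from \eqref{eq:adm} and the monotonicity of $\varphi$.

Suppose that $\Y$ is not balanced. A balancing flag for $\Y$ then has at least two layers. The first slope is at most $\nu$, so every layer of $\Y$ is $\nu$-spread. We apply the induction hypothesis in each layer and sum using \eqref{eq:flag}.

Suppose finally that $\X$ is not balanced. Take a balancing flag for $\X$, with dimensions $n_i<n$ and slopes $x_1\ge x_2\ge\cdots$. Let $y_i$ be the slope of $\Y_i$. Inside layer $i$, apply part 2 to the $x_i$-spread source $\X_i$, using a balancing flag for $\Y_i$. By concavity of $\varphi$ this gives
\[
D(\X_i+\Y_i)\le x_in_i\varphi(y_i)+\kappa n_i.
\]
As $\Y$ is $\nu$-spread, $\sum_{i\le j}n_iy_i\le\nu\sum_{i\le j}n_i$ for every $j$. Concavity and monotonicity then give $\sum_{i\le j}n_i\varphi(y_i)\le\varphi(\nu)\sum_{i\le j}n_i$. Summing by parts,
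\[
\sum_ix_in_i\varphi(y_i)\le\varphi(\nu)\sum_ix_in_i=\varphi(\nu)D(\X).
\]
An application of \eqref{eq:flag} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
The admissible numbers form a closed set containing $1$. Let $\kappa$ be the least of them. By Lemma~\ref{lem:split} and the bound $\varphi(\lambda)\le C\lambda$, it suffices to show that $\kappa=0$.

Suppose that $\kappa>0$, and let $\X,\Y$ be balanced sources of slopes $x,y$. We always have $D(\X+\Y)\le n\min(x,y)$. So if $\min(x,y)\le\kappa/2$, or if $y\ge y_0$, then \eqref{eq:adm} holds with $\kappa/2$ in place of $\kappa$. Assume from now on that $x>\kappa/2$ and $\kappa/2<y<y_0$.

Fix one of the laws $P_b$ in Lemma~\ref{lem:double}. Take a balancing flag for it, with dimensions $n_i$ and slopes $t_1\ge t_2\ge\cdots$. By Proposition~\ref{prop:power}, the source $(P_b)_i+(P_b)_i$ is $\psi(t_i)$-spread. Hence so is the layer $(P_b+P_b)_i$, which has less side information. Apply part 2 of Lemma~\ref{lem:split} along this flag, once to $P_b$ and once to $P_b+P_b$. We obtain
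\begin{align*}
D(\X+P_b)+D(\X+P_b+P_b)&\le x\sum_in_i\big(\varphi(t_i)+\varphi(\psi(t_i))\big)+2\kappa n\\
&\le xn\,\theta\big(D(P_b)/n\big)+2\kappa n,
\end{align*}
using Lemma~\ref{lem:phi} and the concavity of $\theta$.

Now $\E_bD(P_b)=D(\Y^+)\le2yn$. Averaging over $b$ and applying Lemma~\ref{lem:double}, we conclude that
\[
\frac{D(\X+\Y)}{n}\le\frac{x\,\theta(2y)}{2}+\kappa\le x\varphi(y)+\kappa-c_1(\kappa/2)^{2+\rho}.
\]
Thus $\max\{\kappa/2,\ \kappa-c_1(\kappa/2)^{2+\rho}\}$ is admissible, contrary to the choice of $\kappa$.
\end{proof}

\subsection{Almost-periodicity over a subspace}\label{sec:subspace}

If a random variable $Z$ has density $F$, then $D(Z_V)$ is the relative entropy of $F$ with respect to $F*\mu_V$. So $D(Z_V)$ measures how far $F$ is from being $V$-invariant.

\begin{corollary}[Entropic almost-periodicity]\label{cor:entropic}
For every $G$-valued $Y$ and every $\lambda>0$ there is a subspace $V$ of codimension at most $D(Y)/\lambda$ such that, for every $X$ independent of $Y$,
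\[
D\big((X+Y)_V\big)\le C\lambda D(X_V)\le C\lambda D(X).
\]
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:reg} to make $Y_V$ $\lambda$-spread. Then $D((X+Y)_V)\le D(X_V+Y_V)$, and Theorem~\ref{thm:contraction} applies on $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
Let $Y$ be uniform on $A$, so that $D(Y)\le L$. Define $\lambda$ by $(C\lambda)^{k-1}L=\eps^2/8$, and take $V$ from Corollary~\ref{cor:entropic}. Then
\[
\codim V\le L/\lambda\le8C\eps^{-2/(k-1)}L^{k/(k-1)}.
\]
Let $Z$ be the sum of $k$ independent copies of $Y$. Its density is $F=\mu_A^{*k}$. Using the corollary $k-1$ times gives $D(Z_V)\le\eps^2/8$. By Pinsker's inequality, $\|F-F*\mu_V\|_1\le\sqrt{2D(Z_V)}\le\eps/2$. The theorem follows because $F*\mu_V$ is $V$-invariant.
\end{proof}

\section{An improved Bogolyubov--Ruzsa lemma}

We first prove the existence statement, and then show how to find the subspace.

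\subsection{Subspaces in iterated sumsets}\label{sec:br}

\begin{theorem}[Bogolyubov--Ruzsa lemma with exponent $k/(k-1)$]\label{thm:br}
Let $A\subseteq\F_2^n$ have density at least $\alpha$, and let $k\ge2$. There is a subspace $V$ of codimension $O(\log^{k/(k-1)}(2/\alpha))$ such that $\mu_A^{*2k}(v)\ge1/2$ for every $v\in V$. In particular, $V\subseteq2kA$. The implied constant is absolute.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:ap} with $\eps=1/2$, and write $F=\mu_A^{*k}$. If $\|\tau_vF-F\|_1\le1/2$, then $\E\min(F,\tau_vF)\ge3/4$. So
\begin{equation}\label{eq:count}
\mu_A^{*2k}(v)=\E\,[F\cdot\tau_vF]\ge\big(\E\min(F,\tau_vF)\big)^2\ge\tfrac12.
\end{equation}
This holds for every $v\in V$.
\end{proof}

With $L=\log(2/\alpha)$ and $k=\lceil\log L\rceil+2$ we have $L^{1/(k-1)}\le2$, so the codimension is $O(L)$. The theorem also transfers to sets of small doubling.

\begin{corollary}
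If $A\subseteq\F_2^n$ is non-empty and $|A+A|\le K|A|$, then for every $k\ge2$ the set $2kA$ contains a subspace of size at least $\exp\big(-O(\log^{k/(k-1)}(2K))\big)|A|$.
\end{corollary}

\begin{proof}
By \cite[Theorem 1.2]{GGMT}, $A$ is covered by at most $2K^{12}$ cosets of a subspace $U$ with $|U|\le|A|$. One of them contains at least $|A|/(2K^{12})$ points of $A$. So $|U|\ge|A|/(2K^{12})$, and a translate of $A$ has density at least $1/(2K^{12})$ in $U$. Apply Theorem~\ref{thm:br} inside $U$.
\end{proof}

\subsection{Subspaces in iterated sumsets -- algorithmic version}\label{sec:algo}

The algorithm of \cite{BRTW} handles $k=2$. It achieves codimension $O(L^4)$ with failure probability $\delta$ in time $2^{O(L^4)}\operatorname{polylog}(1/\delta)\,n^3\log n$.

\begin{theorem}[Algorithmic Bogolyubov--Ruzsa lemma]\label{thm:algo}
There is a randomized algorithm with the following guarantee. Its input is $k\ge2$, parameters $\alpha,\delta\in(0,1)$, and a membership oracle for a set $A\subseteq\F_2^n$ of density at least $\alpha$. Let $L=\log(2/\alpha)$. With probability at least $1-\delta$, it outputs a basis of $V^\perp$, where $V$ is a subspace of codimension $O(L^{k/(k-1)})$ on which $\mu_A^{*2k}\ge1/2$. Its running time is
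\[
2^{O(L^{k/(k-1)})}\cdot\operatorname{polylog}(2/\delta)\cdot n^2\log(2n).
\]
\end{theorem}

The algorithm does not follow the proof of Theorem~\ref{thm:ap}. That theorem tells us that the spectrum of $(\mu_A^{*k})^{1/2}$ is concentrated on some small subspace. We compute the large Fourier coefficients and take the span of a random sample of them. Square roots of densities play a similar role in the existence proofs of \cite{HKL,PRS}.

\begin{theorem}[Goldreich--Levin {\cite{GL}}; see {\cite[Section 3.5]{OD}}]\label{thm:gl}
Given oracle access to $q:\F_2^n\to[0,1]$ and $\nu,\delta\in(0,1)$, one can compute a list of $O(\nu^{-2})$ frequencies which, with probability at least $1-\delta$, contains every $\gamma$ with $|\widehat q(\gamma)|\ge\nu$. This takes $n\log(2n)\operatorname{poly}(1/\nu,\log(2/\delta))$ evaluations of $q$ and operations on $n$-bit vectors.
\end{theorem}

We may assume that $k\le\lceil\log L\rceil+2$. Indeed, we shall prove that the output satisfies $\|\tau_v\mu_A^{*k}-\mu_A^{*k}\|_1\le1/2$, and this persists when $k$ increases.

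Put $F=\mu_A^{*k}$ and $\eta=1/1000$. Let $d\ge L$ be an integer of size $O(L^{k/(k-1)})$ that bounds the codimension in Theorem~\ref{thm:ap} for $\eps=\eta$. The integer $r=O(1/\alpha+\log(2/\delta))$ is fixed in the proof.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\texttt{Find-Subspace}
\begin{enumerate}
\item By rejection sampling, draw independent $z_1,\dots,z_r$, each a sum of $k-1$ independent uniform elements of $A$. Define $q(x)=\big(\frac1r\sum_i1_A(x+z_i)\big)^{1/2}$.
\item Apply Theorem~\ref{thm:gl} to $q$ with $\nu^2=\alpha\eta2^{-d}$, obtaining a list $\Gamma$. For each $\gamma\in\Gamma$, compute by sampling a weight $w(\gamma)\ge0$ within $\alpha\eta/|\Gamma|$ of $\widehat q(\gamma)^2$.
\item Set $W=\{0\}$. While $w(\Gamma\setminus W)>8\eta\,w(\Gamma)$, choose $\gamma\in\Gamma\setminus W$ with probability proportional to $w(\gamma)$, and replace $W$ by $\operatorname{span}(W,\gamma)$.
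\item If $\dim W\le4d$, output a basis of $W$. Otherwise repeat step 3, making at most $\lceil\log(4/\delta)\rceil$ attempts in all.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
Let $\alpha_0\ge\alpha$ be the density of $A$, and put $\widetilde F=q^2/\alpha_0=\frac1r\sum_i\tau_{z_i}\mu_A$. This is a probability density whose expectation over the $z_i$ is $F$. A variance computation gives $\E\|\widetilde F-F\|_1\le(\alpha r)^{-1/2}$. Changing one $z_i$ changes $\|\widetilde F-F\|_1$ by at most $2/r$. By the bounded differences inequality, we can therefore choose $r$ so that $\|\widetilde F-F\|_1\le\eta$ with probability at least $1-\delta/4$. We also allow failure probability $\delta/4$ for the rejection sampling, and $\delta/4$ for step 2. Assume that none of these failures occurs.

Let $g=\widetilde F^{1/2}=q/\sqrt{\alpha_0}$, so that $\|g\|_2=1$. By Theorem~\ref{thm:ap} there is a subspace $V_0$ of codimension at most $d$ with $\|F-F*\mu_{V_0}\|_1\le\eta$. The function $g_0=(F*\mu_{V_0})^{1/2}$ has its spectrum in $W_0=V_0^\perp$. Since $(\sqrt a-\sqrt b)^2\le|a-b|$,
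\[
\sum_{\gamma\notin W_0}\widehat g(\gamma)^2\le\|g-g_0\|_2^2\le\|\widetilde F-F*\mu_{V_0}\|_1\le2\eta.
\]
Each $\gamma\in W_0\setminus\Gamma$ has $\widehat g(\gamma)^2\le\eta2^{-d}$, so $\sum_{\gamma\notin\Gamma}\widehat g(\gamma)^2\le3\eta$. Moreover $\sum_{\gamma\in\Gamma}|w(\gamma)/\alpha_0-\widehat g(\gamma)^2|\le\eta$. It follows that
\[
1-4\eta\le w(\Gamma)/\alpha_0\le1+\eta,\qquad w(\Gamma\setminus W_0)\le3\eta\alpha_0\le4\eta\,w(\Gamma).
\]

Consequently each frequency chosen in step 3 lies in $W_0$ with conditional probability at least $1/2$. The chosen frequencies are linearly independent, so at most $d$ of them lie in $W_0$. Hence $\E\dim W\le2d$. By Markov's inequality each attempt succeeds with probability at least $1/2$, so all attempts fail with probability at most $\delta/4$.

For the output $W$ we have
\[
\sum_{\gamma\notin W}\widehat g(\gamma)^2\le3\eta+\eta+8\eta(1+\eta)\le13\eta.
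\]
So $\|\tau_vg-g\|_2^2\le52\eta$ for all $v\in V=W^\perp$. By the Cauchy--Schwarz inequality,
\[
\|\tau_vF-F\|_1\le2\eta+\|\tau_vg-g\|_2\,\|\tau_vg+g\|_2\le2\eta+2\sqrt{52\eta}\le\tfrac12.
\]
Now \eqref{eq:count} gives $\mu_A^{*2k}(v)\ge1/2$.

It remains to bound the time. Step 1 needs $O(kr\alpha^{-1}\log(kr/\delta))$ queries, and each evaluation of $q$ takes time $O(rn)$. The quantities $k$, $1/\alpha$, $1/\nu$ and $|\Gamma|$ are all $2^{O(d)}$. The total is therefore $2^{O(d)}\operatorname{polylog}(2/\delta)\,n^2\log(2n)$.
\end{proof}

\section{Large subspaces in sums of two and three sets}\label{sec:sumsets}

For fixed density and large $n$, the best earlier bound for $A+A$ that we know of is the following.

\begin{theorem}[Sanders \cite{San11}]
If $A\subseteq\F_2^n$ has density $\alpha$, then $A+A$ contains a subspace of dimension $\Omega(\alpha n)$.
\end{theorem}

We replace the factor $\alpha$ by a negative power of $\log(2/\alpha)$.

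\begin{theorem}[Subspaces in $2A$ and $3A$]\label{thm:sumsets}
Let $A\subseteq\F_2^n$ have density at least $\alpha$, and let $L=\log(2/\alpha)$.
\begin{enumerate}
\item For every $p\ge1$, the set $A+A$ contains all but a $2^{-p}$ fraction of some subspace of codimension $O(pL^3)$.
\item The set $A+A$ contains a subspace of dimension $\lfloor cn/L^3\rfloor$, where $c>0$ is absolute.
\item The set $3A$ contains an affine subspace of codimension $O(L^4)$.
\end{enumerate}
\end{theorem}

Statements like parts 1 and 3 were proved by Kelley and Meka \cite{KM}, with exponent $9$ in part 3, and were improved by Bloom and Sisask \cite{BS}. Their bounds in part 1 are at least quadratic in $p$. Linear dependence on $p$ is what yields a dimension linear in $n$.

The aim is to bound the $p$th moment of $\mu_A*\mu_A$. Sifting, as in \cite{KM}, produces sets of deficiency about $pL$. Making their convolutions almost-periodic with constant error would cost codimension $(pL)^2$. We use Corollary~\ref{cor:entropic} with an error of order $p$ instead, which costs only about $pL^2$. This is enough to compare the $2p$th moment with the $p$th, and we then iterate.

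\begin{lemma}[Halving the exponent]\label{lem:halve}
Let $A\subseteq G$ have density at least $2^{-L}$, let $F=\mu_A*\mu_A$, and let $\xi>0$. For integers $p\ge1$ and subspaces $V\leq G$ define
\[
N_p(V)=\big(\E_{v\in V}F(v)^p\big)^{1/p},\qquad M_p=\max_{V\le G}\big(\log N_p(V)-\xi\codim V\big).
\]
Then $M_{2p}\le M_p+4L\sqrt{C\xi p}$.
\end{lemma}

\begin{proof}
Let $\alpha_0$ be the density of $A$, and let $V$ attain $M_{2p}$. For $u\in G^{2p}$ put
\[
A_u=\{x\in V: x+u_i\in A\text{ for all }i\},\qquad\beta_u=|A_u|/|V|.
\]
Choose $(u,x,y)$ uniformly among the triples with $x,y\in A_u$, and let $Z=x+y$. For fixed $x,y\in V$, the proportion of $u$ with $x,y\in A_u$ is $(\alpha_0^2F(x+y))^{2p}$. So $Z$ has density $(F/N_{2p}(V))^{2p}$ on $V$. Its deficiency there is non-negative, which says that
\begin{equation}\label{eq:sift1}
\E\log F(Z)\ge\log N_{2p}(V).
\end{equation}
The law of $u$ is proportional to $\beta_u^2$, and the uniform average of $\beta_u$ is $\alpha_0^{2p}$. Write $L_u=\log(1/\beta_u)$. By the Jensen and Cauchy--Schwarz inequalities,
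\begin{equation}\label{eq:sift2}
\E L_u\le\log\frac{\sum_u\beta_u}{\sum_u\beta_u^2}\le\log\alpha_0^{-2p}\le2pL.
\end{equation}

Fix $u$. Then $x$ and $y$ are independent and uniform on $A_u$. Apply Corollary~\ref{cor:entropic} inside $V$, with a parameter $\lambda$ to be chosen. We obtain $V_u\le V$, of codimension at most $L_u/\lambda$ in $V$, such that the law of $Z$ given $u$ satisfies $D(Z_{V_u})\le C\lambda L_u$.

For any random variable $Z'$ supported on $\{z\in Q:F(z)>0\}$, where $Q$ is a coset of $V_u$, Jensen's inequality gives
\[
\E\log F(Z')^p\le\dim V_u-H(Z')+\log\E_{z\in Q}F(z)^p.
\]
The function $F^p$ has non-negative Fourier coefficients, so its average on $Q$ is at most its average $N_p(V_u)^p$ on $V_u$. Take $Z'$ to be $Z$ conditioned on its coset, and average over the cosets. This gives
\[
\E[\log F(Z)\mid u]\le\frac{C\lambda L_u}{p}+\log N_p(V_u)\le M_p+\xi\codim V+\Big(\frac{C\lambda}{p}+\frac{\xi}{\lambda}\Big)L_u.
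\]
To finish, choose $\lambda=\sqrt{\xi p/C}$, average over $u$, and use \eqref{eq:sift1} and \eqref{eq:sift2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sumsets}]
We may take $p\ge2$ to be a power of $2$. Put $\xi=1/(6400CpL^2)$. Among all affine subspaces $x_0+V$, choose one that maximizes
\[
\log\frac{|A\cap(x_0+V)|}{|V|}-\xi\codim V.
\]
Then $\codim V\le L/\xi=6400CpL^3$, and $A'=(A+x_0)\cap V$ has density at least $\alpha$ in $V$. From now on we work in the ambient space $V$, with $F=\mu_{A'}*\mu_{A'}$.

By maximality, $\|\mu_{A'}*\mu_U\|_\infty\le2^{\xi\codim U}$ for every $U\le V$. Since $N_1(U)=\langle\mu_{A'},\mu_{A'}*\mu_U\rangle$, we have $M_1\le0$. Applying Lemma~\ref{lem:halve} with exponents $1,2,4,\dots,2p$ gives
\[
\log\|F\|_{4p}\le M_{4p}\le10L\sqrt{4C\xi p}=\tfrac14.
\]
The Fourier coefficients of $F-1$ are non-negative, and hence so are all its moments. The binomial theorem now gives
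\[
2^p\ge\E F^{4p}\ge\binom{4p}{p}\E(F-1)^p\ge4^p\|F-1\|_p^p.
\]
So $\|F-1\|_p\le1/2$. In particular, $F$ vanishes on at most a $2^{-p}$ fraction of $V$. Its support lies in $A+A$, which proves part 1.

For part 2, let $p\ge2$ be the largest power of $2$ with $(6400CL^3+1)p\le n$. If there is none, the claim is trivial for small $c$. Otherwise $\dim V\ge p$. Choose a uniformly random subspace of $V$ of dimension $p-1$. As $0\in A+A$, the expected number of its points outside $A+A$ is at most
\[
(2^{p-1}-1)\,2^{-p}\,\frac{|V|}{|V|-1}<1.
\]
So some such subspace lies in $A+A$, and $p-1=\Omega(n/L^3)$.

For part 3, let $p\ge2$ be a power of $2$ with $L\le p\le2L$. By H\"older's inequality, for every $x\in V$,
\[
\big|\mu_{A'}^{*3}(x)-1\big|\le\|F-1\|_p\,\|\mu_{A'}\|_{p/(p-1)}\le\tfrac12\alpha^{-1/p}<1.
\]
Hence $V\subseteq3A'$, and so $x_0+V\subseteq3A$.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma~\ref{lem:phi}}\label{app:phi}

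For $0\le b\le1/(1+\rho)$ define
\[
h_b(u)=u-\Big(\frac1{1+\rho}-b\Big)u^{1+\rho}\qquad(0\le u\le1).
\]
Extend $h_b$ to $u\ge1$ as an affine function with slope $h_b'(1)=(1+\rho)b$. Each $h_b$ is concave, non-decreasing and non-negative, and $h_0(u)\le\min(u,1)$.

Fix $b=(1-2^{-\rho})/(2+2\rho)$, and define $t_0>0$ by $19t_0^\rho=b^{1+\rho}$. Set
\[
y_0=\frac{t_0}{2},\qquad\varphi(y)=\frac{h_0(y/t_0)}{h_0(1/2)},\qquad\theta(y)=\frac{h_b(y/t_0)}{h_0(1/2)}.
\]
Property 1 holds with $C=1/(t_0h_0(1/2))$.

Write $u=y/t_0$, so that $\psi(y)/t_0=(bu)^{1+\rho}$. Then
\[
h_0\big((bu)^{1+\rho}\big)\le\min\big((bu)^{1+\rho},1\big)\le b\min(u^{1+\rho},u).
\]
On the other hand, $h_b(u)-h_0(u)$ equals $bu^{1+\rho}$ when $u\le1$, and equals $b+(1+\rho)b(u-1)\ge bu$ when $u\ge1$. This proves property 2.

Finally, for $u\le1/2$,
\[
h_0(u)-\tfrac12h_b(2u)=\Big(\frac{2^\rho-1}{1+\rho}-2^\rho b\Big)u^{1+\rho}=\frac{2^\rho-1}{2+2\rho}\,u^{1+\rho}.
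\]
This gives property 3. \qed

\end{document}
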